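\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Sing}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{SSS}{Schinzel--Schlickewei--Schmidt}
\newtheorem*{HB}{Heath-Brown}
\newtheorem*{MM}{Minkowski and Mahler}
\newtheorem*{MVE}{The Mean Value Estimate}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\title[Quadratic congruences at the square-root scale]{Quadratic congruences at the square-root scale: Small solutions and small fractional parts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

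\begin{abstract}
We prove that an integral quadratic form in four or more variables has a non-zero solution modulo $q$ of length $O(q^{1/2+\eps})$, uniformly in the form and for every modulus $q$. This was conjectured by Heath-Brown, and the exponent $1/2$ is optimal. It was known when $q$ has at most two prime factors, but for general $q$ it was not known in any fixed number of variables. The main new ingredient is a mean value estimate for incomplete Gauss sums in several variables. We also obtain an asymptotic formula for the solutions of a nonsingular quadratic congruence at the scale $q^{1/2+\eps}$, and the optimal exponent $2$ for small fractional parts of real quadratic forms in at least $26$ variables.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we determine the exponent for the least non-zero solution of a homogeneous quadratic congruence in $n\geq 4$ variables. We then use the result to determine the exponent for small fractional parts of real quadratic forms in $n\geq 26$ variables. In both problems the earlier exponents approached the optimal one only as $n\to\infty$. We use the circle method, and we control the minor arcs by a random walk on a finite family of lattices.

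\subsection{Small solutions of quadratic congruences}
For a quadratic form $Q\in\Z[x_1,\dots,x_n]$ and a modulus $q\in\N$, define
\begin{align*}
m(Q;q)&:=\min\{|x| : x\in\Z^n\setminus\{0\},\ Q(x)\equiv 0 \bmod q\},\\
B_n(q)&:=\max_Q m(Q;q).
\end{align*}
The maximum is over all integral forms in $n$ variables, including the singular ones. Setting a variable equal to zero shows that $B_{n+1}(q)\leq B_n(q)$, and a sum of squares shows that $B_n(q)\geq q^{1/2}$. The question is: \emph{for which $n$ is $1/2$ the true exponent?} For square-free $q$ one has $B_2(q)\geq q$ and $B_3(q)\gtrsim q^{2/3}$ (see \cite{HB85,HB16}), so at least four variables are needed.

\subsection{Previous results and conjectures}
The basic upper bound was proved in \cite{SSS} by applying Minkowski's theorem to a lattice made up of solutions.
\begin{SSS}
If $n\geq3$ is odd, then $B_n(q)\lesssim q^{\frac12+\frac1{2n}}$.
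\end{SSS}
This settles the case $n=3$. For a prime $p$, Heath-Brown \cite{HB85} combined such lattices with Fourier analysis to show that $B_4(p)\lesssim p^{1/2}\log p$. Cochrane removed the logarithm in \cite{Co91}. Products of two primes are treated in \cite{Co90} and \cite{HB91}, and the latter paper contains the best bounds that we know of for general moduli.
\begin{HB}
If $q$ has at most two prime factors, then $B_4(q)\lesssim q^{\frac12+\eps}$. For every $q$ one has $B_4(q)\lesssim q^{\frac58+\eps}$, and $B_n(q)\lesssim q^{\frac12+\frac3{n^2}+\eps}$ for even $n$.
\end{HB}
It is also explained in \cite{HB91} how $5/8$ can be lowered to $13/21$. The expected bound is stated in the introduction of \cite{HB16}.
\begin{conjecture}[Heath-Brown]\label{conj}
If $n\geq4$ and $\eps>0$, then $B_n(q)\lesssim_\eps q^{\frac12+\eps}$ for all $q\in\N$.
\end{conjecture}

There is an older, real version of the problem. Write $\|t\|$ for the distance from $t$ to $\Z$. One asks for the largest $c(n)$ such that
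\begin{equation}\label{eq:fractional}
\min_{x\in\Z^n,\ 0<|x|\leq N}\|Q(x)\|\lesssim_{n,\eps} N^{-c(n)+\eps}
\end{equation}
uniformly over real quadratic forms $Q$. The form $|x|^2/(2N^2)$ shows that $c(n)\leq2$. Heilbronn \cite{Hei} proved that $c(1)\geq1/2$, and Danicic \cite{Dan} that $c(n)\geq n/(n+1)$. Schinzel, Schlickewei and Schmidt used their theorem on congruences to show that $c(n)\to2$. Their bounds were improved by Baker and Harman \cite{BH}; see \cite[Chapter 9]{Baker} for an account. As far as we know, $c(n)$ had not been determined for any $n$.

\subsection{Summary of results}
Our main result is Conjecture~\ref{conj}.
\begin{thm}\label{thm:main}
Let $n\geq4$ and $\eps>0$. For every quadratic form $Q\in\Z[x_1,\dots,x_n]$ and every $q\in\N$, there is a non-zero $x\in\Z^n$ with
\[
Q(x)\equiv0\bmod q\qquad\text{and}\qquad |x|\lesssim_\eps q^{\frac12+\eps}.
\]
\end{thm}

When the form is nonsingular modulo $q$ we can count solutions near any point, and we can allow terms of lower degree.
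\begin{thm}\label{thm:asymptotic}
Let $n\geq4$, and let $f\in\Z[x_1,\dots,x_n]$ be a quadratic polynomial whose Hessian determinant is coprime to $q$. For $1\leq N\leq q$, $u\in\R^n$ and $\eps>0$,
\[
\sum_{\substack{x\in\Z^n\\ f(x)\equiv0\bmod q}}e^{-\pi|x-u|^2/N^2}
=\Sing\,\frac{N^n}{q}+O_{n,\eps}\bigl(N^2q^{\frac n2-2+\eps}\bigr),
\]
where $\Sing:=q^{1-n}\#\{x\bmod q: f(x)\equiv0\bmod q\}$ satisfies $\Sing\geq\varphi(q)/q$.
\end{thm}
\begin{cor}\label{cor:covering}
If $f$ is as in Theorem~\ref{thm:asymptotic} and $q\geq q_0(n,\eps)$, then every ball of radius $q^{\frac12+\eps}$ in $\R^n$ contains an integer solution of $f(x)\equiv0\bmod q$.
\end{cor}
For diagonal forms modulo powers of a fixed prime, asymptotic formulas at this scale were obtained by Baier, Bhandari and Haldar \cite{BBH}. Our last result says that $c(n)=2$ in \eqref{eq:fractional} for all $n\geq26$.
\begin{thm}\label{thm:fractional}
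Let $n\geq26$ and $\eps>0$. For every real quadratic form $Q$ in $n$ variables and every $N\geq1$, there is an $x\in\Z^n$ with
\[
0<|x|\leq N\qquad\text{and}\qquad\|Q(x)\|\lesssim_\eps N^{-2+\eps}.
\]
\end{thm}
\begin{rem}
Both the exponent and the number of variables in Theorem~\ref{thm:main} are best possible. In Theorem~\ref{thm:fractional} the exponent is best possible, but we do not expect the number $26$ to be.
\end{rem}
\begin{rem}
As in the work of G\"otze \cite{Got} and of Buterus, G\"otze, Hille and Margulis \cite{BGHM}, we bound a quadratic exponential sum by the height $\alpha$ of a lattice in $\R^{2n}$. Moments of $\alpha$ can be estimated by the system of inequalities of Eskin, Margulis and Mozes \cite{EMM}. Those papers average over a real parameter, and the resulting bounds depend on the size of the coefficients of $Q$. Here the coefficients may be as large as $q$. The new step is to average instead by multiplying the numerator of the frequency $a/d$ by a ratio of two small auxiliary primes modulo $d$. This requires nothing of the factorization of $d$, and the coefficients of $Q$ play no role.
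\end{rem}

\subsection{Structure of the paper}
Section~\ref{sec:notation} fixes notation, and section~\ref{sec:machinery} collects the facts that we need about lattices. In section~\ref{sec:general} we state Theorem~\ref{thm:general}, a version of Theorem~\ref{thm:main} for arbitrary lattices. Section~\ref{sec:mve} proves The Mean Value Estimate, on which all of our theorems rest. In section~\ref{sec:asymptotic} we insert it into the circle method and obtain Theorem~\ref{thm:asymptotic}. We prove Theorem~\ref{thm:general} in section~\ref{sec:proof} and deduce Theorem~\ref{thm:fractional} in section~\ref{sec:fractional}.

\section{Notations}\label{sec:notation}
\begin{itemize}
\item $|x|$ is the Euclidean norm, $e(t):=e^{2\pi it}$, and $\varphi$ is Euler's function. $U_d$ is the group of units modulo $d$; the group $U_1$ has one element.
\item $F\lesssim G$ means $|F|\leq CG$, and $F\asymp G$ means $F\lesssim G\lesssim F$. Constants may depend on the dimension and on the exponents $\beta,\eps,\eta$. They never depend on the form, the modulus or the lattice.
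\item A \emph{lattice} is a discrete subgroup of a Euclidean space. It is \emph{full} if it spans that space. Its covolume in its own span is $\det\Lambda$, with $\det\{0\}:=1$, and its successive minima are $\lambda_1(\Lambda)\leq\lambda_2(\Lambda)\leq\cdots$. The dual of a full lattice is $\Lambda^*$.
\item The \emph{saturation} of a sublattice $\Delta\subset\Lambda$ is the intersection of $\Lambda$ with the real span of $\Delta$. We call $\Delta$ \emph{primitive} if it equals its saturation.
\item For $0\leq k\leq\operatorname{rank}\Lambda$ we put
\[
\alpha_k(\Lambda):=\max\{(\det\Delta)^{-1}:\Delta\subset\Lambda\text{ of rank }k\},\qquad
\alpha(\Lambda):=\max_k\alpha_k(\Lambda).
\]
The first maximum is attained at a primitive sublattice. Note that $\alpha(\Lambda)\geq\alpha_0(\Lambda)=1$.
\end{itemize}

\section{Some machinery from the geometry of numbers}\label{sec:machinery}
The results in this section are known.

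\subsection{Successive minima and determinants}
We use two classical theorems; see \cite[Chapter VIII]{Cas}.
\begin{MM}
A lattice $\Lambda$ of rank $m$ satisfies $\lambda_1(\Lambda)\cdots\lambda_m(\Lambda)\asymp\det\Lambda$. If $\Lambda$ is full, then $\lambda_i(\Lambda)\lambda_{m+1-i}(\Lambda^*)\asymp1$ for $1\leq i\leq m$.
\end{MM}
The first statement, applied to sublattices, gives $\alpha_k(\Lambda)\asymp(\lambda_1\cdots\lambda_k)^{-1}$. Hence $\alpha(\Lambda)\asymp\prod_i\max(1,\lambda_i^{-1})$, and in particular $\alpha(\Lambda)\lesssim1$ if $\lambda_1\gtrsim1$. Expanding in a reduced basis shows that $\Lambda$ has $O(\prod_i(1+t/\lambda_i))$ points of length at most $t$. Consequently, for $t\geq0$,
\begin{equation}\label{eq:gaussian}
\sum_{z\in\Lambda}e^{-\pi|z|^2/2}\lesssim\alpha(\Lambda)
\qquad\text{and}\qquad
\sum_{z\in\Lambda,\ |z|\geq t}e^{-\pi|z|^2}\lesssim\alpha(\Lambda)e^{-t^2}.
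\end{equation}

If $\Delta_0$ is a primitive sublattice of $\Delta$, then $\det\Delta$ is the product of $\det\Delta_0$ and the determinant of the projection of $\Delta$ orthogonally to $\Delta_0$. Thus, if $\Phi$ is a linear map of norm at most $1$ and $\Phi\Delta$ is discrete, then
\begin{equation}\label{eq:kernel}
\det(\Delta\cap\ker\Phi)\,\det(\Phi\Delta)\leq\det\Delta.
\end{equation}
If $\Delta$ and $\Gamma$ are primitive sublattices of the same lattice, we may take $\Phi$ to be the projection orthogonally to $\Gamma$. This gives the inequality
\begin{equation}\label{eq:submodular}
\det(\Delta\cap\Gamma)\,\det(\Delta+\Gamma)\leq\det\Delta\,\det\Gamma
\end{equation}
used in \cite[Section 5]{EMM}.

\subsection{Weyl's inequality on a lattice}
The following form of Weyl differencing is essentially the one in \cite{Got,BGHM}.
\begin{lemma}\label{lem:weyl}
Let $L\subset\R^n$ be a full lattice, let $B$ be a real symmetric matrix, and put $\Lambda:=\{(x,y):x\in L,\ y\in Bx+L^*\}$. Then $\det\Lambda=1$ and $\alpha(\Lambda)\asymp\alpha_n(\Lambda)$. Moreover, uniformly in $u,\xi\in\R^n$,
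\[
\Bigl|\sum_{x\in L}e^{-\pi|x-u|^2}e\bigl(\tfrac12x\cdot Bx+\xi\cdot x\bigr)\Bigr|^2\lesssim\frac{\alpha(\Lambda)}{\det L}.
\]
\end{lemma}
\begin{proof}
We have $\det\Lambda=\det L\det L^*=1$. As $B$ is symmetric, the form $x\cdot y'-x'\cdot y$ takes integer values on $\Lambda\times\Lambda$. So the isometry $(x,y)\mapsto(y,-x)$ maps $\Lambda$ into $\Lambda^*$, and it is onto because the determinants agree. By Mahler's theorem $\lambda_n(\Lambda)\lesssim1\lesssim\lambda_{n+1}(\Lambda)$, whence $\alpha(\Lambda)\asymp\alpha_n(\Lambda)$.

Expand the square with summation variables $x+h$ and $x$. It is at most
\[
\sum_{h\in L}e^{-\pi|h|^2/2}\Bigl|\sum_{x\in L}e^{-2\pi|x-u+h/2|^2}e(x\cdot Bh)\Bigr|
\leq\frac{2^{-n/2}}{\det L}\sum_{(h,y)\in\Lambda}e^{-\pi(|h|^2+|y|^2)/2},
\]
by Poisson summation in $x$. Now apply \eqref{eq:gaussian}.
\end{proof}

\section{Quadratic forms on lattices and the general form of Theorem~\ref{thm:main}}\label{sec:general}
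Let $L\subset\R^n$ be a full lattice and let $Q$ be a quadratic form taking integer values on $L$. Write $Q(x)=\frac12x\cdot Ax$ with $A$ symmetric. Since $x'\cdot Ax=Q(x+x')-Q(x)-Q(x')$, we have $AL\subset L^*$. We say that $Q$ is \emph{nonsingular modulo $d$} if $A$ induces a bijection $L/dL\to L^*/dL^*$. Equivalently, $\det(x_i\cdot Ax_j)$ is coprime to $d$ for a basis $x_1,\dots,x_n$ of $L$.

We will remove the primes at which $Q$ is singular by passing to a sublattice, and we have no control over the shape of that sublattice. We therefore prove the following statement.
\begin{thm}\label{thm:general}
Let $L$ be a lattice of rank $4$, let $Q:L\to\Z$ be a quadratic form, and let $q\in\N$ and $\eps>0$. There is a non-zero $x\in L$ with
\[
Q(x)\equiv0\bmod q\qquad\text{and}\qquad|x|\lesssim_\eps q^{\frac12+\eps}(\det L)^{\frac14}.
\]
\end{thm}
Theorem~\ref{thm:main} follows by setting $x_5=\dots=x_n=0$ and taking $L=\Z^4$.

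\section{The Mean Value Estimate}\label{sec:mve}
Let $L\subset\R^n$, $Q$ and $A$ be as at the start of section~\ref{sec:general}, and suppose that $Q$ is nonsingular modulo $d$. For $a\in U_d$ define
\[
\Lambda_a:=\Bigl\{(x,y):x\in L,\ y\in\frac adAx+L^*\Bigr\}\subset\R^{2n}.
\]
This is a full lattice of determinant $1$. Let $\pi_1(x,y):=x$ and $\pi_2(x,y):=y$. Because $aA$ is bijective modulo $d$, the images and kernels of these projections do not depend on $a$:
\begin{equation}\label{eq:projections}
\begin{aligned}
\pi_1\Lambda_a&=L,&\qquad Y&:=\Lambda_a\cap\ker\pi_1=\{0\}\times L^*,\\
\pi_2\Lambda_a&=d^{-1}L^*,&\qquad X&:=\Lambda_a\cap\ker\pi_2=dL\times\{0\}.
\end{aligned}
\end{equation}
Put
\[
D:=d\,\alpha(L)\alpha(L^*)\qquad\text{and}\qquad H_d:=\alpha(dL)\alpha(d^{-1}L^*).
\]
Applying \eqref{eq:kernel} with $\Phi=\pi_2$ gives the pointwise bound
\begin{equation}\label{eq:pointwise}
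\alpha(\Lambda_a)\leq H_d\leq D^n.
\end{equation}

Let $\Delta\subset\Lambda_a$ be primitive of rank $k$, and let $r_i$ be the rank of $\pi_i\Delta$. Define
\[
\kappa(\Delta):=r_1+r_2-k.
\]
Then $0\leq\kappa(\Delta)\leq n$. We call $\Delta$ \emph{split} if $\kappa(\Delta)=0$, that is, if its span is a product $W_1\times W_2$ of two subspaces of $\R^n$. Let
\[
K_d:=\max\{(\det\Delta)^{-1}:a\in U_d,\ \Delta\subset\Lambda_a\text{ primitive and split}\}.
\]
The zero lattice is split, so $K_d\geq1$. The main result of this section says that, on average over $a$, only the split sublattices matter.
\begin{MVE}
If $0<\beta<2/n$, then there is a constant $C=C(n,\beta)$ such that
\[
\frac1{\varphi(d)}\sum_{a\in U_d}\alpha(\Lambda_a)^\beta\lesssim(\log3D)^CK_d^\beta.
\]
\end{MVE}
We prove this in sections~\ref{sec:step} and~\ref{sec:system}, and we bound $K_d$ in section~\ref{sec:split}.

\subsection{One step of the random walk}\label{sec:step}
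For primitive $\Delta\subset\Lambda_a$, let $\iota_i(\Delta)$ be the index of $\pi_i\Delta$ in its saturation in $\pi_i\Lambda_a$, and put $\iota(\Delta):=\iota_1(\Delta)\iota_2(\Delta)$. An index is a ratio of determinants, so \eqref{eq:kernel} and \eqref{eq:projections} give
\[
\iota_1(\Delta)\leq\alpha(L)\alpha(L^*)\det\Delta\qquad\text{and}\qquad\iota_2(\Delta)\leq H_d\det\Delta.
\]
In particular,
\begin{equation}\label{eq:iota}
\iota(\Delta)\leq D^{n+1}\qquad\text{if }\det\Delta\leq1.
\end{equation}

\begin{lemma}\label{lem:step}
Let $R\geq2$, and let $\ell_1\neq\ell_2$ be primes in $(R,2R]$ which do not divide $d$. Let $a\in U_d$ and $a':=a\ell_1\ell_2^{-1}\in U_d$. There is a rank-preserving bijection $\Delta\mapsto\Delta'$ from the primitive sublattices of $\Lambda_a$ to those of $\Lambda_{a'}$ such that
\[
\frac{\det\Delta}{\det\Delta'}\leq4^nR^{(\nu-1)\kappa(\Delta)},
\]
where $\nu\in\{0,1,2\}$ is the number of the primes $\ell_1,\ell_2$ that divide $\iota(\Delta)$.
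\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda_a$ and $g(x,y):=(\ell_2x,\ell_1y)$. Since $a'\ell_2\equiv a\ell_1\bmod d$, we have $g\Lambda\subset\Lambda_{a'}$. Thus $\Lambda^+:=g^{-1}\Lambda_{a'}$ contains $\Lambda$, with index $\det g=(\ell_1\ell_2)^n$. It also contains $\ell_1^{-1}Y$ and $\ell_2^{-1}X$, because $X,Y\subset\Lambda_{a'}$. Both $X$ and $Y$ are primitive of rank $n$ in $\Lambda$. Comparing orders, we see that the $\ell_1$-part and the $\ell_2$-part of the group $\Lambda^+/\Lambda$ are
\[
(\Lambda+\ell_1^{-1}Y)/\Lambda\qquad\text{and}\qquad(\Lambda+\ell_2^{-1}X)/\Lambda.
\]

Let $\Delta\subset\Lambda$ be primitive, with rank $k$ and span $W$. Put $\Delta^+:=W\cap\Lambda^+$ and $\Delta':=g\Delta^+$. This defines the bijection. The group $\Delta^+/\Delta$ embeds in $\Lambda^+/\Lambda$. Its $\ell_1$-part consists of the classes of the vectors $z/\ell_1$ with $z\in\Delta\cap(\ell_1\Lambda+Y)$. For $z\in\Lambda$, the condition $z\in\ell_1\Lambda+Y$ is equivalent to $\pi_1z\in\ell_1\pi_1\Lambda$. The same reasoning applies to $\ell_2$, and so
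\[
[\Delta^+:\Delta]=\ell_1^{u_1}\ell_2^{u_2},\qquad
u_i:=\dim_{\F_{\ell_i}}\ker\bigl(\pi_i:\Delta/\ell_i\Delta\to\pi_i\Lambda/\ell_i\pi_i\Lambda\bigr).
\]

We need two facts about the $u_i$. First, the map $\pi_i:\Delta\to\pi_i\Lambda$ has rank $r_i$, and the product of its non-zero elementary divisors is $\iota_i(\Delta)$. Its rank modulo a prime is therefore at most $r_i$, with equality if the prime does not divide $\iota_i(\Delta)$. Hence
\begin{equation}\label{eq:good}
u_i=k-r_i\qquad\text{if }\ell_i\nmid\iota(\Delta).
\end{equation}
Second, we always have
\begin{equation}\label{eq:bad}
u_1\leq r_2\qquad\text{and}\qquad u_2\leq r_1.
\end{equation}
To see this, let $\ell\in\{\ell_1,\ell_2\}$. The space $\Delta/\ell\Delta$ embeds in $\Lambda/\ell\Lambda$, since $\Delta$ is primitive. The index of $\Lambda$ in $\pi_1\Lambda\times\pi_2\Lambda$ is $d^n$, which is prime to $\ell$. So the map $(\pi_1,\pi_2)$ modulo $\ell$ is injective on $\Delta/\ell\Delta$. Each of the two projections is thus injective on the kernel of the other, and \eqref{eq:bad} follows.

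If $\nu=0$, then \eqref{eq:good} gives $u_1+u_2-k=-\kappa(\Delta)$. If $\nu=1$, we use \eqref{eq:good} for one prime and \eqref{eq:bad} for the other to get $u_1+u_2-k\leq0$. If $\nu=2$, then \eqref{eq:bad} gives $u_1+u_2-k\leq\kappa(\Delta)$. Finally, $g$ expands every length by a factor of at least $R$, and $u_1+u_2\leq2n$. Therefore
\[
\frac{\det\Delta}{\det\Delta'}=\frac{\ell_1^{u_1}\ell_2^{u_2}\det\Delta}{\det(g\Delta)}\leq4^nR^{u_1+u_2-k}.\qedhere
\]
\end{proof}

\subsection{The system of inequalities}\label{sec:system}
The passage from a single sublattice to the functions $\alpha_k$ follows \cite[Section 5]{EMM}; see \cite{EM} for its use with random walks.

Fix $0<\beta<2/n$ and put $R:=C_0(\log3D)^{C_0}$, where $C_0=C_0(n,\beta)$ is large. Let $\mathcal P$ be the set of primes in $(R,2R]$ which do not divide $d$. As $d\leq D$, Chebyshev's estimate gives $\#\mathcal P\gtrsim R/\log R$. Let $\mathbb E$ denote the average over ordered pairs of distinct primes $\ell_1,\ell_2\in\mathcal P$, and write $a'=a\ell_1\ell_2^{-1}$ as above. Put $\omega:=(4R)^{n\beta}$.

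\begin{lemma}\label{lem:system}
For $a\in U_d$ and $0<k<2n$,
\[
\mathbb E\,\alpha_k(\Lambda_{a'})^\beta\leq\frac12\alpha_k(\Lambda_a)^\beta+\omega K_d^\beta
+\omega\sum_{i=1}^{\min(k,2n-k)}\bigl(\alpha_{k-i}(\Lambda_a)\alpha_{k+i}(\Lambda_a)\bigr)^{\beta/2}.
\]
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:step}, every primitive $\Gamma\subset\Lambda_a$ satisfies
\begin{equation}\label{eq:crude}
(\det\Gamma')^{-\beta}\leq\omega(\det\Gamma)^{-\beta}.
\end{equation}
This proves the lemma if $\alpha_k(\Lambda_a)\leq K_d$. Otherwise choose a primitive $\Delta$ of rank $k$ with $(\det\Delta)^{-1}=\alpha_k(\Lambda_a)>K_d$. Then $\det\Delta<1$ and $\Delta$ is not split, so $1\leq\kappa(\Delta)\leq n$.

Let $\delta$ be the proportion of the primes in $\mathcal P$ that divide $\iota(\Delta)$. By \eqref{eq:iota} we have $\delta\lesssim(\log3D)(\log R)/R$. Separating the cases $\nu=0,1,2$ in Lemma~\ref{lem:step}, we get
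\begin{equation}\label{eq:contraction}
\mathbb E\Bigl(\frac{\det\Delta}{\det\Delta'}\Bigr)^\beta\leq4^{n\beta}\bigl(R^{-\beta}+2\delta+\delta^2R^{n\beta}\bigr)\leq\frac12.
\end{equation}
The last inequality holds for large $C_0$ because $n\beta<2$.

Any other primitive $\Gamma\subset\Lambda_a$ of rank $k$ has $\det\Gamma\geq\det\Delta$. The lattices $\Delta\cap\Gamma$ and $\Delta+\Gamma$ have ranks $k-i$ and $k+i$ for some $1\leq i\leq\min(k,2n-k)$. By \eqref{eq:submodular},
\[
(\det\Gamma)^{-2}\leq(\det\Delta\det\Gamma)^{-1}\leq\alpha_{k-i}(\Lambda_a)\alpha_{k+i}(\Lambda_a).
\]
By \eqref{eq:crude}, the last term in the lemma therefore bounds $(\det\Gamma')^{-\beta}$ for all such $\Gamma$. Together with \eqref{eq:contraction}, this completes the proof.
\end{proof}

\begin{proof}[Proof of The Mean Value Estimate]
Let $M_k$ be the average of $\alpha_k(\Lambda_a)^\beta$ over $a\in U_d$, so that $M_0=M_{2n}=1$. For each pair $\ell_1,\ell_2$, the map $a\mapsto a'$ permutes $U_d$. Averaging Lemma~\ref{lem:system} over $a$ and using the Cauchy--Schwarz inequality, we obtain
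\begin{equation}\label{eq:system}
M_k\leq2\omega K_d^\beta+2n\omega\max_{1\leq i\leq\min(k,2n-k)}(M_{k-i}M_{k+i})^{1/2}
\end{equation}
for $0<k<2n$. Put $\Omega:=4n\omega$, and choose $k\in\{0,\dots,2n\}$ to maximize $M_k\Omega^{-k(2n-k)}$. For this $k$,
\[
(M_{k-i}M_{k+i})^{1/2}\leq\Omega^{-i^2}M_k.
\]
If $0<k<2n$, then \eqref{eq:system} gives $M_k\leq2\omega K_d^\beta+M_k/2$. Otherwise $M_k=1$. In either case $M_k\leq\Omega K_d^\beta$. By the choice of $k$, it follows that $M_j\leq\Omega^{n^2+1}K_d^\beta$ for every $j$. Sum over $j$ and recall the choice of $R$.
\end{proof}

\subsection{Bounds for split sublattices}\label{sec:split}
For a primitive sublattice $I\subset L$, define
\[
I^{(d)}:=\{x\in I: x'\cdot Ax\equiv0\bmod d\text{ for all }x'\in I\}.
\]
Note that $I^{(1)}=I$ and $L^{(d)}=dL$. The first bound below is for Theorem~\ref{thm:asymptotic}, and the second is for Theorem~\ref{thm:general}.
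\begin{lemma}\label{lem:split}
\leavevmode
\begin{enumerate}
\item If $L=N^{-1}\Z^n$ with $1\leq N\leq d$, then $K_d=1$.
\item For every $L$ we have $K_d\leq\alpha(L^*)\max_I(\det I^{(d)})^{-1}$, where $I$ runs over the primitive sublattices of $L$, including $\{0\}$ and $L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\Delta\subset\Lambda_a$ be primitive with span $W_1\times W_2$. Put $\Gamma_1:=\pi_1\Delta\subset L$ and $\Gamma_2:=L^*\cap W_2$, so that $\Delta\cap\ker\pi_1=\{0\}\times\Gamma_2$. Then $\Gamma_i$ has rank $r_i$ and spans $W_i$. By \eqref{eq:kernel},
\begin{equation}\label{eq:product}
\det\Delta\geq\det\Gamma_1\det\Gamma_2.
\end{equation}

(1) Put $L_1:=L\cap W_1$. The group $L_1/dL_1$ has $d^{r_1}$ elements, and $aA$ maps it injectively to $L^*/dL^*$. If $(x,y)\in\Delta$, then $dy\in\Gamma_2$ and $dy\equiv aAx\bmod dL^*$. So $aA\Gamma_1$ lands in the image of $\Gamma_2$, which has $d^{r_2}$ elements. Hence $[L_1:\Gamma_1]\geq\max(1,d^{r_1-r_2})$. Also $\det L_1\geq N^{-r_1}$ and $\det\Gamma_2\geq N^{r_2}$. Therefore
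\[
\det\Delta\geq N^{r_2-r_1}\max(1,d^{r_1-r_2})\geq1.
\]

(2) The dot product takes integer values on $\Gamma_1\times\Gamma_2$. Its left and right kernels are $\Gamma_1^0:=\Gamma_1\cap W_2^\perp$ and $\Gamma_2^0:=\Gamma_2\cap W_1^\perp$. Choose vectors $x_1,\dots,x_\rho$ and $y_1,\dots,y_\rho$ which represent bases of $\Gamma_1/\Gamma_1^0$ and $\Gamma_2/\Gamma_2^0$. Then $(x_i\cdot y_j)$ is a nonsingular integer matrix. It does not change if we project the $x_i$ orthogonally to $\Gamma_1^0$ and the $y_j$ orthogonally to $\Gamma_2^0$. The Cauchy--Schwarz inequality in $\bigwedge^\rho\R^n$ now gives
\[
1\leq|\det(x_i\cdot y_j)|\leq\frac{\det\Gamma_1}{\det\Gamma_1^0}\cdot\frac{\det\Gamma_2}{\det\Gamma_2^0}.
\]
With \eqref{eq:product} this shows that $\det\Delta\geq\det\Gamma_1^0/\alpha(L^*)$.

Let $I$ be the saturation of $\Gamma_1^0$ in $L$, so that $I\subset W_2^\perp$. Given $x\in\Gamma_1^0$, there is an $m\in L^*$ with $\frac adAx+m\in W_2$. Taking the dot product with $x'\in I$ shows that $d\mid x'\cdot Ax$. Thus $\Gamma_1^0\subset I^{(d)}$. These lattices have the same rank, so $\det\Gamma_1^0\geq\det I^{(d)}$.
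\end{proof}

\begin{rem}
The Mean Value Estimate fails for $\beta>2/n$. Take $d$ odd, $L=d^{-1/2}\Z^n$ and $Q(x)=d|x|^2$, so that $K_d=1$. If $2a\equiv1\bmod d$, then $\Lambda_a$ contains $(x,x)$ for all $x\in L$. Hence $\alpha(\Lambda_a)\gtrsim d^{n/2}$ for this $a$.
\end{rem}

\section{The asymptotic formula}\label{sec:asymptotic}
In this section $n\geq4$, $L\subset\R^n$ is a full lattice, $V:=(\det L)^{-1}$, and $Q:L\to\Z$ is nonsingular modulo $q$. Let $f(x)=Q(x)+m_0\cdot x+c$ with $m_0\in L^*$ and $c\in\Z$. For $u\in\R^n$ we estimate
\[
Z:=\sum_{x\in L,\ q\mid f(x)}e^{-\pi|x-u|^2}.
\]

\subsection{The circle method decomposition}
For $d\mid q$, $a\in U_d$ and $m\in L^*$, define
\begin{align*}
S(a,d)&:=\sum_{x\in L}e^{-\pi|x-u|^2}e\Bigl(\frac{af(x)}d\Bigr),\\
G(a,d,m)&:=d^{-n}\sum_{x\in L/dL}e\Bigl(\frac{af(x)+m\cdot x}d\Bigr).
\end{align*}
When we expand $|G(a,d,m)|^2$ with variables $x+h$ and $x$, the sum over $x$ vanishes unless $aAh\in dL^*$, that is, unless $h\in dL$. Thus
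\begin{equation}\label{eq:gauss}
|G(a,d,m)|=d^{-n/2}.
\end{equation}
By orthogonality,
\[
\Sing:=q^{1-n}\#\{x\in L/qL:q\mid f(x)\}=\sum_{d\mid q}\sum_{a\in U_d}G(a,d,0).
\]
This is multiplicative in $q$. By \eqref{eq:gauss}, its factor at a prime $p\mid q$ is at least $1-\sum_{i\geq1}\varphi(p^i)p^{-2i}=1-1/p$. Hence
\begin{equation}\label{eq:singular}
\Sing\geq\frac{\varphi(q)}q\gtrsim\frac1{\log2q}.
\end{equation}
Using orthogonality once more, we have
\begin{equation}\label{eq:decomposition}
Z=\Sing\,\frac Vq+\frac1q\sum_{d\mid q}E(d),\qquad
E(d):=\sum_{a\in U_d}\bigl(S(a,d)-VG(a,d,0)\bigr).
\end{equation}
The fractions $a/d$ with small $d$ play the part of major arcs, and the others that of minor arcs.

\subsection{Major and minor arc bounds}
\begin{lemma}\label{lem:major}
Let $\lambda:=\lambda_1(L^*)$. If $d\mid q$ and $d\leq\lambda$, then $E(d)\lesssim Vd^{1-\frac n2}e^{-(\lambda/d)^2}$.
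\end{lemma}
\begin{proof}
Poisson summation on each coset of $dL$ gives
\[
S(a,d)=V\sum_{m\in L^*}G(a,d,m)\,e(-m\cdot u/d)\,e^{-\pi|m|^2/d^2}.
\]
Bound the terms with $m\neq0$ by \eqref{eq:gauss} and \eqref{eq:gaussian}. Here $\alpha(d^{-1}L^*)\lesssim1$, because $\lambda/d\geq1$.
\end{proof}

\begin{lemma}\label{lem:minor}
For $d\mid q$ and $\eta>0$, in the notation of section~\ref{sec:mve},
\[
E(d)\lesssim Vd^{1-\frac n2}+D^\eta\,d\,V^{\frac12}K_d^{\frac2n}H_d^{\frac12-\frac2n}.
\]
\end{lemma}
\begin{proof}
The first term comes from \eqref{eq:gauss}. For $0<\beta<2/n$, Lemma~\ref{lem:weyl} and \eqref{eq:pointwise} give
\[
|S(a,d)|\lesssim V^{\frac12}\alpha(\Lambda_a)^{\frac12}\leq V^{\frac12}H_d^{\frac12-\frac2n}D^{2-n\beta}\alpha(\Lambda_a)^\beta.
\]
Choose $\beta$ with $2-n\beta\leq\eta/2$, sum over $a$, and apply The Mean Value Estimate.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotic}]
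Rescale so that $L=N^{-1}\Z^n$. Then $V=N^n$, $\lambda_1(L^*)=N$ and $D=dN^n\leq q^{n+1}$. If $d\leq N$, Lemma~\ref{lem:major} gives
\[
E(d)\lesssim N^nd^{1-\frac n2}(d/N)^{n-2}=N^2d^{\frac n2-1}.
\]
If $d>N$, then $H_d=(d/N)^n$, and $K_d=1$ by Lemma~\ref{lem:split}. Lemma~\ref{lem:minor} gives
\[
E(d)\lesssim N^nd^{1-\frac n2}+q^{\frac\eps2}dN^{\frac n2}(d/N)^{\frac n2-2}\lesssim q^{\frac\eps2}N^2d^{\frac n2-1}.
\]
The theorem follows from \eqref{eq:decomposition}, \eqref{eq:singular} and the divisor bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:covering}]
We may assume that $\eps\leq1$. Let $u$ be the centre of the ball, and apply Theorem~\ref{thm:asymptotic} with $N=q^{(1+\eps)/2}$ and with $\eps/2$ in place of $\eps$. The error term is $O(N^nq^{-1-\eps/2})$, so the weighted count is $\gtrsim N^n/(q\log q)$ for large $q$. The integer points outside the ball have total weight $O(N^ne^{-q^\eps})$, which is smaller.
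\end{proof}

\section{Proof of Theorem~\ref{thm:general}}\label{sec:proof}
For a general lattice the quantity $K_d$ may be too large for the circle method. We show that this can happen only if there is already a small solution. For this we use lattices made up of solutions, as in \cite{SSS}.

\begin{lemma}\label{lem:isotropic}
Let $p$ be an odd prime. A quadratic form on $\F_p^r$ vanishes on a subspace of codimension at most $2$ if $r\leq3$, or if $r=4$ and the form is singular.
\end{lemma}
\begin{proof}
For $r\leq2$ take the zero subspace. For $r=3$ Chevalley's theorem gives an isotropic line. For $r=4$ take the span of a non-zero vector in the radical and an isotropic line in a complement to that vector.
\end{proof}

\begin{lemma}\label{lem:nosmall}
Let $q$ be odd and square-free. Suppose that no $x\in L$ with $0<|x|\leq1$ satisfies $q\mid Q(x)$. Then $\det I^{(d)}\gtrsim(d/q)^2$ for every $d\mid q$ and every primitive $I\subset L$ of rank at most $3$.
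\end{lemma}
\begin{proof}
This is trivial if $I=\{0\}$. Otherwise, for each prime $p$ dividing $q/d$, use Lemma~\ref{lem:isotropic} to choose a subspace of $I/pI$ of codimension at most $2$ on which $Q$ vanishes. Let $\Gamma$ consist of the vectors in $I^{(d)}$ which reduce into all of these subspaces. Then $[I^{(d)}:\Gamma]\leq(q/d)^2$. For $x\in I^{(d)}$ we have $d\mid x\cdot Ax=2Q(x)$, so $q\mid Q(x)$ for all $x\in\Gamma$. Hence $\lambda_1(\Gamma)>1$, and $\det\Gamma\gtrsim1$ by Minkowski's theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We may assume that $L\subset\R^4$ and $\eps\leq1$. We begin with three standard reductions.

First, write $q=2^jq_0^2q_1$ with $j\in\{0,1\}$ and $q_1$ odd and square-free. If $x$ is a solution modulo $q_1$, then $2^jq_0x$ is a solution modulo $q$. So we may assume that $q$ is odd and square-free.

Second, let $q'$ be the product of the primes $p\mid q$ modulo which $Q$ is singular. By Lemma~\ref{lem:isotropic} there is a sublattice $L'\subset L$, of index dividing $q'^2$, on which $Q$ is divisible by $q'$. The restriction of $Q$ to $L'$ is nonsingular modulo $q/q'$, and
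\[
(q/q')^{\frac12+\eps}(\det L')^{\frac14}\leq q^{\frac12+\eps}(\det L)^{\frac14}.
\]
So we may assume that $Q$ is nonsingular modulo $q$.

Third, $q$ times a shortest vector of $L$ is a solution of length $O(q(\det L)^{1/4})$. So we may assume that $q$ is large in terms of $\eps$.

Now put $T:=q^{\eps/2}$, and rescale $L$ so that
\[
V=(\det L)^{-1}=q^2T^4.
\]
Then $q^{\frac12+\eps}(\det L)^{\frac14}=T$. Suppose, for a contradiction, that there is no solution with $0<|x|\leq T$.

Lemma~\ref{lem:nosmall} with $d=1$ shows that every sublattice of $L$ of rank at most $3$ has determinant $\gtrsim q^{-2}$. For a primitive vector $m\in L^*$ we have $|m|=V\det(L\cap m^\perp)$. It follows that
\begin{equation}\label{eq:shape}
\alpha(L)\lesssim V,\qquad\lambda_1(L^*)\gtrsim T^4,\qquad\alpha(L^*)\lesssim1.
\end{equation}
In particular $D\lesssim q^5$ for every $d\mid q$. We next apply part (2) of Lemma~\ref{lem:split}. We use Lemma~\ref{lem:nosmall} when $I\neq L$, and $\det L^{(d)}=d^4/V$ when $I=L$. The result is
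\begin{equation}\label{eq:Kd}
K_d\lesssim\frac{q^2}{d^2}+\frac V{d^4}=\frac V{d^2}\bigl(T^{-4}+d^{-2}\bigr).
\end{equation}

Take $n=4$, $f=Q$ and $u=0$ in section~\ref{sec:asymptotic}. If $d\leq T^2$, then Lemma~\ref{lem:major} and \eqref{eq:shape} give $E(d)\lesssim VT^{-2}$. If $d>T^2$, then Lemma~\ref{lem:minor} and \eqref{eq:Kd} give
\[
E(d)\lesssim\frac Vd+q^{\eps/4}\,d\,V^{\frac12}K_d^{\frac12}\lesssim q^{\eps/4}\,VT^{-2}.
\]
Recall that $T^2=q^\eps$. By \eqref{eq:decomposition}, \eqref{eq:singular} and the divisor bound,
\[
Z=\frac Vq\bigl(\Sing+O(q^{-\eps/2})\bigr)\gtrsim\frac{qT^4}{\log q}.
\]
On the other hand, every non-zero vector counted by $Z$ has length greater than $T$. So \eqref{eq:gaussian} and \eqref{eq:shape} give $Z\leq1+O(Ve^{-T^2})\lesssim1$. This is a contradiction for large $q$.
\end{proof}

\section{Small fractional parts of quadratic forms}\label{sec:fractional}
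In this section we prove Theorem~\ref{thm:fractional}. The general plan is that of \cite{SSS,BH}. If there is no small fractional part, then some exponential sums are large. This makes $Q$ close to a rational form on a sublattice, and there we solve a congruence. To avoid a loss in the exponent we compare three large sums at nearby frequencies. The spacing of large values of quadratic exponential sums was exploited, for a different purpose, by Bentkus and G\"otze \cite{BG}.

We may take $n=26$ and $\eps<1$. Write $Q(x)=x\cdot Bx$ with $B$ symmetric. Let $N$ be large in terms of $\eps$, and put
\[
J:=N^{2-\eps}\qquad\text{and}\qquad P:=N^{2-\eps/2}.
\]
Since $\eps$ is arbitrary, it is enough to derive a contradiction from the assumption that
\begin{equation}\label{eq:assumption}
\|Q(x)\|>J^{-1}\qquad\text{for all }x\in\Z^n\text{ with }0<|x|\leq N\log N.
\end{equation}

\subsection{Three large exponential sums}
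For $t\in\Z$ define the lattice
\[
\Lambda(t):=\{(x,N^2y):x\in\Z^n,\ y\in tBx+\Z^n\}.
\]
Each of its non-zero vectors has length at least $1$.

\begin{lemma}\label{lem:three}
Assume \eqref{eq:assumption}. Then there are $M\geq1$ and $t_1,t_2,t_3\in\Z$ with the following properties.
\begin{enumerate}
\item Each $\Lambda(t_i)$ has a sublattice $\Delta_i$ of rank $n$ with $\det\Delta_i\lesssim(M\log N)^2$.
\item The integers $r:=t_2-t_1$ and $s:=t_3-t_1$ satisfy
\[
1\leq r\leq2|s|M^{-6/13}\qquad\text{and}\qquad|s|\lesssim PM^{-7/13}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\theta_j:=\sum_{x\in\Z^n}e^{-\pi|x|^2/N^2}e(jQ(x))$, so that $|\theta_j|=|\theta_{-j}|\leq\theta_0\asymp N^n$. Fix a smooth function $\psi\geq0$, supported in $[-1,1]$, with integral $1$. By Poisson summation, \eqref{eq:assumption} and \eqref{eq:gaussian},
\[
\sum_{j\in\Z}\widehat\psi(j/J)\,\theta_j=J\sum_{x\in\Z^n}e^{-\pi|x|^2/N^2}\sum_{k\in\Z}\psi\bigl(J(Q(x)+k)\bigr)\lesssim J.
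\]
On the left, the term $j=0$ is $\theta_0$. The terms with $|j|>P$ contribute $O(1)$, by the rapid decay of $\widehat\psi$. Hence $\sum_{1\leq j\leq P}|\theta_j|\gtrsim N^n$.

Arrange these terms in decreasing order. Since $\sum_{M\leq P}1/M\lesssim\log N$, there is an $M$ such that the first $M$ terms are all $\gtrsim N^n/(M\log N)$. The same lower bound holds for $\theta_0$. Lemma~\ref{lem:weyl}, for the lattice $N^{-1}\Z^n$ and the matrix $2jN^2B$, gives
\[
|\theta_j|^2\lesssim N^n\alpha_n\bigl(N^{-1}\Lambda(2j)\bigr)=N^{2n}\alpha_n\bigl(\Lambda(2j)\bigr).
\]
We have thus found $M+1$ integers $t\in[0,2P]$ for which $\Lambda(t)$ has a sublattice as in (1).

There are $M$ gaps between consecutive members of this set. Put $k:=\lceil M^{6/13}\rceil$, and form $\lfloor M/k\rfloor\gtrsim M^{7/13}$ disjoint blocks of $k$ consecutive gaps. One of the blocks has total length $b\lesssim PM^{-7/13}$. Let $[t_1,t_2]$ be its shortest gap, and let $t_3$ be an endpoint of the block at maximal distance from $t_1$. We allow $t_3=t_2$. Then $1\leq r\leq b/k$ and $b/2\leq|s|\leq b$, which proves (2).
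\end{proof}

\subsection{Reduction to a congruence}
\begin{lemma}\label{lem:congruence}
Assume \eqref{eq:assumption}, and let $M,r,s$ be as in Lemma~\ref{lem:three}. There are a lattice $L$ of rank $4$, a homomorphism $x:L\to\Z^n$ and a quadratic form $F:L\to\Z$ such that
\begin{enumerate}
\item $(\det L)^{1/2}\lesssim M^{6/13}\log N$;
\item $0<|x(z)|\leq|z|$ for all $z\in L$ with $0<|z|<N^2$;
\item $\displaystyle\Bigl|Q(x(z))-\frac{F(z)}r\Bigr|\leq\frac{2|z|^2}{|s|N^2}$ for all $z\in L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write the vectors of $\Delta_1\times\Delta_2\times\Delta_3$ as $z=(x_i,N^2y_i)_{i=1}^3$, and let $\Gamma$ be the sublattice on which $x_1=x_2=x_3$. This is the kernel of the map $z\mapsto\frac12(x_1-x_2,x_1-x_3)$, which has norm at most $1$ and takes values in $\frac12\Z^{2n}$. So $\Gamma$ has rank at least $3n-2n=26$, and \eqref{eq:kernel} gives $\det\Gamma\lesssim(M\log N)^6$. The successive minima $\mu_i$ of $\Gamma$ are all at least $1$. By Minkowski's theorem,
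\begin{equation}\label{eq:minima}
\mu_4^{23}\lesssim(M\log N)^6\qquad\text{and}\qquad(\mu_1\mu_2\mu_3\mu_4)^{26/4}\lesssim(M\log N)^6.
\end{equation}
Let $L$ be generated by independent vectors $v_1,\dots,v_4\in\Gamma$ with $|v_i|=\mu_i$. The second bound in \eqref{eq:minima} gives (1).

For $z\in L$ let $x=x(z)$ be the common value of $x_1,x_2,x_3$. Then $|x|\leq|z|$ and $|y_i|\leq|z|/N^2$. If $x=0$, then each $y_i$ lies in $\Z^n$, so that $z=0$ or $|z|\geq N^2$. This gives (2).

The vectors $m_i:=t_iBx-y_i$ lie in $\Z^n$ and depend linearly on $z$. We have $t_iQ(x)=x\cdot m_i+x\cdot y_i$. Taking differences,
\begin{equation}\label{eq:two}
rQ(x)=F(z)+E(z)\qquad\text{and}\qquad sQ(x)=F'(z)+E'(z),
\end{equation}
where
\begin{align*}
F&:=x\cdot(m_2-m_1),& E&:=x\cdot(y_2-y_1),\\
F'&:=x\cdot(m_3-m_1),& E'&:=x\cdot(y_3-y_1).
\end{align*}
These are quadratic forms on $L$. The forms $F$ and $F'$ take integer values, while $|E(z)|,|E'(z)|\leq2|z|^2/N^2$.

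By \eqref{eq:two}, the form $sE-rE'=rF'-sF$ takes integer values on $L$. For $|z|\leq2\mu_4$, Lemma~\ref{lem:three} and \eqref{eq:minima} give
\[
|sE(z)-rE'(z)|\lesssim\frac{|s|\mu_4^2}{N^2}\lesssim\frac P{N^2}M^{\frac{12}{23}-\frac7{13}}\log N\leq N^{-\eps/2}\log N,
\]
because $12/23<7/13$. For large $N$ this form therefore vanishes at every $v_i$ and every $v_i+v_j$, and so it vanishes identically. Thus $Q(x)-F(z)/r=E(z)/r=E'(z)/s$, which gives (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fractional}]
Assume \eqref{eq:assumption}. Apply Theorem~\ref{thm:general} to the lattice $L$ and the form $F$ of Lemma~\ref{lem:congruence}, with modulus $r\lesssim N^2$ and with $\eps/16$ in place of $\eps$. We obtain a non-zero $z\in L$ with $r\mid F(z)$ and
\[
|z|^2\lesssim r^{1+\eps/8}M^{6/13}\log N\lesssim|s|N^{\eps/4}\log N.
\]
Since $|s|\lesssim N^{2-\eps/2}$, we have $|z|\leq N$ for large $N$. Hence $0<|x(z)|\leq N$. As $F(z)/r$ is an integer,
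\[
\|Q(x(z))\|\leq\frac{2|z|^2}{|s|N^2}\lesssim N^{-2+\eps/4}\log N.
\]
This contradicts \eqref{eq:assumption} once $N$ is large in terms of $\eps$.
\end{proof}

\begin{thebibliography}{BGHM22}

\bibitem[BBH24]{BBH}
S.~Baier, A.~Bhandari, and A.~Haldar, \emph{Small solutions to inhomogeneous and homogeneous quadratic congruences modulo prime powers}, arXiv:2406.12758 (2024).

\bibitem[Bak86]{Baker}
R.~C. Baker, \emph{Diophantine inequalities}, London Math. Soc. Monographs (N.S.), vol.~1, Oxford University Press, 1986.

\bibitem[BH82]{BH}
R.~C. Baker and G.~Harman, \emph{Small fractional parts of quadratic forms}, Proc. Edinburgh Math. Soc. (2) \textbf{25} (1982), 269--277.

\bibitem[BG97]{BG}
V.~Bentkus and F.~G\"otze, \emph{On the lattice point problem for ellipsoids}, Acta Arith. \textbf{80} (1997), 101--125.

\bibitem[BGHM22]{BGHM}
P.~Buterus, F.~G\"otze, T.~Hille, and G.~Margulis, \emph{Distribution of values of quadratic forms at integral points}, Invent. Math. \textbf{227} (2022), 857--961.

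\bibitem[Cas59]{Cas}
J.~W.~S. Cassels, \emph{An introduction to the geometry of numbers}, Springer, Berlin, 1959.

\bibitem[Coc90]{Co90}
T.~Cochrane, \emph{Small zeros of quadratic congruences modulo $pq$}, Mathematika \textbf{37} (1990), 261--272.

\bibitem[Coc91]{Co91}
T.~Cochrane, \emph{Small zeros of quadratic forms modulo $p$, III}, J. Number Theory \textbf{37} (1991), 92--99.

\bibitem[Dan58]{Dan}
I.~Danicic, \emph{An extension of a theorem of Heilbronn}, Mathematika \textbf{5} (1958), 30--37.

\bibitem[EM04]{EM}
A.~Eskin and G.~Margulis, \emph{Recurrence properties of random walks on finite volume homogeneous manifolds}, Random walks and geometry, de Gruyter, Berlin, 2004, 431--444.

\bibitem[EMM98]{EMM}
A.~Eskin, G.~Margulis, and S.~Mozes, \emph{Upper bounds and asymptotics in a quantitative version of the Oppenheim conjecture}, Ann. of Math. (2) \textbf{147} (1998), 93--141.

\bibitem[G\"ot04]{Got}
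F.~G\"otze, \emph{Lattice point problems and values of quadratic forms}, Invent. Math. \textbf{157} (2004), 195--226.

\bibitem[HB85]{HB85}
D.~R. Heath-Brown, \emph{Small solutions of quadratic congruences}, Glasgow Math. J. \textbf{27} (1985), 87--93.

\bibitem[HB91]{HB91}
D.~R. Heath-Brown, \emph{Small solutions of quadratic congruences, II}, Mathematika \textbf{38} (1991), 264--284.

\bibitem[HB16]{HB16}
D.~R. Heath-Brown, \emph{Small solutions of quadratic congruences, and character sums with binary quadratic forms}, Mathematika \textbf{62} (2016), 551--571.

\bibitem[Hei48]{Hei}
H.~Heilbronn, \emph{On the distribution of the sequence $n^2\theta \pmod 1$}, Quart. J. Math. Oxford \textbf{19} (1948), 249--256.

\bibitem[SSS80]{SSS}
A.~Schinzel, H.~P. Schlickewei, and W.~M. Schmidt, \emph{Small solutions of quadratic congruences and small fractional parts of quadratic forms}, Acta Arith. \textbf{37} (1980), 241--248.

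\end{thebibliography}
\end{document}
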